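# Progressions of every length mix in finite simple groups

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Call a complex function *1-bounded* if its modulus is at most 1. For a finite group $G$ put
$$\Lambda_k(G)=\sup\ \mathbb E_{g\in G}\Big|\mathbb E_{x\in G}\prod_{i=0}^{k-1}f_i(xg^i)-\prod_{i=0}^{k-1}\mathbb Ef_i\Big|,$$
the supremum being over 1-bounded $f_i$. If $\Lambda_k(G)$ is small, then every product $A_0\times\dots\times A_{k-1}$ of dense sets contains about the expected number of progressions $(x,xg,\dots,xg^{k-1})$.

**Previous results.** The question of whether progressions mix in quasirandom groups goes back to Gowers [Go]. For $k=3$ this was proved by Tao [T] for $\mathrm{SL}_d(q)$ with $d$ fixed, by Peluse [P1] for simple groups, and by Bhangale, Harsha and Roy [BHR] for all quasirandom groups.

Tao conjectured that $\Lambda_k(\mathrm{SL}_d(q))$ decays like a power of $q$ for every $k$. Beyond $k=3$ he proved one partial result: $k=4$ and $d=2$, with no explicit rate and with $g$ restricted to the half of the group that is diagonalisable over $\mathbb F_q$. As far as I know, $\Lambda_4\to0$ was not known for any family of groups.

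**Theorem A.** For every $k$, $\Lambda_k(G)\to0$ as $|G|\to\infty$ through the nonabelian finite simple groups and the groups $\mathrm{SL}_d(q)$, $d\ge2$.

**Theorem B.** For every $k$ there are $C,c>0$ such that $\Lambda_k(\mathrm{SL}_2(q))\le Cq^{-c}$ for all prime powers $q$.

So Tao's conjecture holds in full for $d=2$, and in qualitative form for all $d$. I do not obtain a power saving for $d\ge3$, and I do not treat general quasirandom groups.

**Method.** Bergelson and Rodríguez-Martín [BR] handle averages along $g^2$ in amenable groups by playing left and right translations against each other. What remains is a conjugation average, which Schur's lemma makes scalar. I apply this idea to *lines* $t\mapsto atb$, where $t$ runs over an abelian subgroup. A line is both a left and a right coset, so structure found on one side can be tested by conjugation averages on the other.

More input is needed, as the counterexample for cubes in [BR] suggests. Section 3 uses the degree lowering of Peluse and Prendiville [P2, PP] to turn a failure of mixing into an exact functional equation on a positive proportion of lines. Section 5 upgrades this to almost every line. Sections 6 and 7 move the equation from an arbitrary maximal torus to the split one, where it is impossible. I also borrow from Host–Kra factors [HK], concatenation [TZ], self-correction in low-degree tests, and Tao's use of the Borel subgroup.

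## 2. Preliminaries

We argue with sequences along a nonprincipal ultrafilter and suppress the index. The integers $k\ge2$ and $s\ge1$ do not depend on the index. A sequence is *negligible* if it tends to $0$, and *large* otherwise.

For Theorem B, negligible means instead "at most $q^{-c}$ for some $c>0$", where $q\to\infty$. Sections 2–4 hold with either meaning. A statement valid for all sequences is uniform in its parameters, since we may choose the worst parameter at each index. I use this when averaging.

Let a finite abelian group $T$ act on a finite set $X$, and write $T[e]$ for its $e$-torsion. For $h\in T^s$ and $\omega\in\{0,1\}^s$ put $h^\omega=\prod h_j^{\omega_j}$ and
$$\Delta_hf(x)=\prod_\omega\mathcal C^{|\omega|}f(h^\omega x),\qquad U_s(f)=\mathbb E_{x,h}\Delta_hf(x),$$
where $\mathcal C$ is complex conjugation. For $\mathbf h=(h^0,h^1)\in T^m\times T^m$, let $h[\omega]$ take its $j$th coordinate from $h^{\omega_j}$. If each $\Phi_j$ is 1-bounded and independent of $h_j$, then repeated Cauchy–Schwarz gives
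$$\Big|\mathbb E_{h\in T^m}\Psi(h)\prod_j\Phi_j(h)\Big|^{2^m}\le\mathbb E_{\mathbf h}\prod_\omega\mathcal C^{|\omega|}\Psi(h[\omega]).\tag{1}$$

A *frame* is a finite set $Y$ with commuting $T$-actions $\sigma_1,\dots,\sigma_m$. A function $\Phi$ on $X\times Y$ is *$j$-invariant* if $\Phi(tx,\sigma_j^tw)=\Phi(x,w)$. If each $\Phi_j$ is 1-bounded and $j$-invariant, then
$$\Big|\mathbb E_{x,w}f(x)\prod_j\Phi_j(x,w)\Big|^{2^m}\le U_m(f).\tag{2}$$
To see this, replace $(x,w)$ by $(t_1\cdots t_mx,\sigma_1^{t_1}\cdots\sigma_m^{t_m}w)$ and use (1).

A product of frames is a frame, carrying the actions of all its factors. The main example is $Y=T^s$, where $\sigma_j^t$ divides $h_j$ by $t$. Here $f(h^\omega x)$ is $j$-invariant whenever $\omega_j=1$.

A *random line* is a random map $\gamma:T\to X$ with each $\gamma(t)$ uniform. Its *cube* is $x_\omega=\gamma(th^\omega)$, with $t,h$ uniform. Put $N_s(f)=\mathbb E_\gamma U_s(f\circ\gamma)$. Then $N_s^{1/2^s}$ is a seminorm, and for 1-bounded $f_\omega$, (2) gives
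$$\Big|\mathbb E\prod_\omega f_\omega(x_\omega)\Big|^{2^s}\le N_s(f_0).\tag{3}$$
For $T\le G$ we use $\gamma(t)=atb$ with $a,b$ uniform in $G$, and write $N_s(f;T)$. The law of this cube is invariant under left translation, right translation and inversion.

Let $\varrho(g)=\max|\chi(g)|/\chi(1)$, over the nontrivial irreducible characters of $G$. Call $(G,T)$ *admissible* if $\mathbb E_T\varrho$ is negligible and $|T[e]|$ is bounded for each fixed $e$.

**Lemma 1.** Let $f$ be 1-bounded on $G$ with mean zero, and put $\varphi(g)=\mathbb E_xf(x)\overline{f(xg)}$. For every $t\in G$,
$$|\mathbb E_c\varphi(c^{-1}tc)|\le\varrho(t),\qquad \mathbb E_g|\varphi(g)|^2\le\sqrt{2\varrho(t)},\qquad\mathbb E_c|\varphi(c^{-1}tc)|^2\le3\sqrt{\varrho(t)}.$$

*Proof.* By Schur's lemma, the average of the conjugates of $t$ acts on each irreducible representation as the scalar $\chi(t)/\chi(1)$. This gives the first bound.

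Schur orthogonality gives $\mathbb E|\varphi|^2\le\max_{\chi\ne1}1/\chi(1)$. The character $|\chi|^2$ contains the trivial character once, so $1\le(\varrho(t)^2+\varrho(t))\chi(1)^2$. This gives the second bound.

Applying the first argument to $f\otimes\bar f$ shows that $\mathbb E_c|\varphi(c^{-1}tc)|^2\le\mathbb E|\varphi|^2+\varrho(t)$. ∎

In particular, for any $H\le G$ and 1-bounded $f$,
$$\mathbb E_{a,b}|\mathbb E_{h\in H}f(ahb)|^2\le|\mathbb Ef|^2+\mathbb E_H\varrho.\tag{4}$$

**Lemma 2.** Let $(g,T)$ be a random pair with conjugation-invariant law. Suppose $T$ is an abelian subgroup centralising $g$, with $|T[k!]|$ bounded. Let $z$ be uniform in $T$. For 1-bounded $f_0,\dots,f_{k-1}$ and each $j$,
$$\mathbb E\Big|\mathbb E_x\prod_if_i(x(gz)^i)\Big|\ll\big(\mathbb EN_k(f_j;T)\big)^{1/2^k}.$$

*Proof.* Put $\phi_i(v)=f_i(xvg^i)$ for $v\in T$. It suffices to bound
$$\mathbb E_{v,z}\ \epsilon(z)\phi_j(v)\prod_{i\ne j}\phi_i(vz^{i-j})$$
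for 1-bounded $\epsilon$. Let $K=k!$ and let $t$ act by $v\mapsto vt^K$. Use the frame $Y=T$ with the trivial action and the actions $z\mapsto zt^{-K/(i-j)}$. Then (2) bounds the $2^k$th power of the average by $U_k(\phi_j)$, computed with increments in the subgroup of $K$th powers.

Averaging over the base point and one increment gives a nonnegative quantity. So we may enlarge the ranges of the increments to $T$ one at a time, at a cost of $|T[K]|$ each. Now average over $x$ and $(g,T)$. ∎

By telescoping, to bound $\Lambda_k$ we may assume that some $f_j$ has mean zero. So we seek pairs for which $gz$ is nearly uniform and $N_k(f_j;T)$ is small.

## 3. Degree lowering

Fix a random line in $X$. For a finite abelian group $A$, a map $P:X\to A$, a set $B\subseteq X$ and $\xi\in\widehat A$, put $f_\xi=1_B\,\xi(P)$. Define
$$r_s(P,B)=\mathbb E_\xi N_s(f_\xi)=\Pr\Big(\text{all }x_\omega\in B,\ \sum_\omega(-1)^{|\omega|}P(x_\omega)=0\Big),$$
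$$\operatorname{col}(P,B)=\mathbb E_\xi|\mathbb Ef_\xi|^2=\Pr_{x,x'\in X}\big(x,x'\in B,\ P(x)=P(x')\big).$$
From now on $A=\widehat T$, written additively. Consider two properties.

- $(\mathrm U_s)$: $N_s(f)$ is negligible for all 1-bounded $f$ of mean zero.
- $(\mathrm R_s)$: if $r_s(P,B)$ is large, then so is $\operatorname{col}(P,B)$.

By the seminorm property, $(\mathrm U_s)$ implies $(\mathrm R_s)$. This remains true when $f,P,B$ are required to be invariant under a given group.

Suppose $f$ violates $(\mathrm U_s)$. Put
$$F_0(x)=\mathbb E\Big(\prod_{\omega\ne0}\mathcal C^{|\omega|}f(x_\omega)\ \Big|\ x_0=x\Big),\qquad F=\tfrac12(F_0-\mathbb EF_0).$$
Then $\mathbb EfF=N_s(f)/2$ is large. Hence $\mathbb E\bar FF_0=2\mathbb E|F|^2$ is large, and by (3) so is $N_s(F)$. Also $\mathbb EF=0$, and
$$F(x)=\mathbb E\Big(\prod_{\omega\ne0}f_\omega(x_\omega)\ \Big|\ x_0=x\Big)\tag{5}$$
for a random family of 1-bounded functions, independent of the cube.

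Let a finite abelian group $V$ act on $X$, preserving the law of the cube. In the next two lemmas, $\Delta$ and $U$ refer to $V$. Put $F_x(v)=F(vx)$.

**Lemma 3.** Suppose $U_{m+2}(F)=\delta$ is large, where $m\ge0$. For $h\in V^m$, let $\chi_h(x)\in\widehat V$ maximise $|\widehat{\Delta_hF_x}|^2$, with ties broken by a fixed order. Let $B_h$ be the set of $x$ where this maximum is at least $\delta/2$. Put
$$\chi_{\mathbf h}=\sum_\omega(-1)^{|\omega|}\chi_{h[\omega]},\qquad B_{\mathbf h}=\bigcap_\omega B_{h[\omega]}.$$
These are $V$-invariant. There are 1-bounded $\psi_{\mathbf h}$, supported on $B_{\mathbf h}$, such that $\psi_{\mathbf h}(vx)=\chi_{\mathbf h}(x)(v)\psi_{\mathbf h}(x)$ and $\mathbb E_{\mathbf h}N_s(\psi_{\mathbf h})$ is large.

*Proof.* Translation preserves the moduli of Fourier coefficients, which gives the invariance. Put $\psi_h(x)=1_{B_h}(x)\widehat{\Delta_hF_x}(\chi_h(x))$ and $\psi_{\mathbf h}=\prod_\omega\mathcal C^{|\omega|}\psi_{h[\omega]}$. Since $U_2(\phi)\le\max|\hat\phi|^2$ for 1-bounded $\phi$,
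$$\mathbb E_{x,h}\Delta_hF(x)\overline{\psi_h(x)}=\mathbb E_{x,h}|\psi_h(x)|^2\ge\delta/2.$$
By (5), the factor $F(h_1\cdots h_mx)$ equals $\mathbb E(\prod_{\omega\neq0}f_\omega(h_1\cdots h_mx_\omega)\mid x_0=x)$. Every other factor of $\Delta_hF(x)$ omits some $h_j$.

Apply (1) for each fixed cube. We find that $\mathbb E\,\overline{\psi_{\mathbf h}(x_0)}\prod_{\omega\ne0}f'_{\omega,\mathbf h}(x_\omega)$ is large, where $f'_{\omega,\mathbf h}$ is a product of translates of $f_\omega$ and $\bar f_\omega$. Now use (3). ∎

**Lemma 4.** Let $\phi$ be a random 1-bounded function on $V$, and let $\chi_h\in\widehat V$ for $h\in\mathcal H\subseteq V^m$. Suppose $\mathbb E_\phi|\widehat{\Delta_h\phi}(\chi_h)|^2$ is large on $\mathcal H$. Suppose also that a large proportion of $\mathbf h$ have all $h[\omega]\in\mathcal H$ and $\chi_{\mathbf h}=0$. Then $\mathbb E_\phi U_{m+1}(\phi)$ is large.

*Proof.* Fix a suitable $h^1$. For a large set of $h\in\mathcal H$ we get $\chi_h=\sum_{j=1}^m\chi_h^{(j)}$, with $\chi^{(j)}_h$ independent of $h_j$. By nonnegativity,
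$$\mathbb E_{\phi,h}\Big|\widehat{\Delta_h\phi}\Big(\sum_j\chi^{(j)}_h\Big)\Big|^2=\mathbb E_{\phi,v,h_0,h}\ \Delta_{(h_0,h)}\phi(v)\prod_j\chi_h^{(j)}(h_0)$$
is large. Every factor except the one at $vh_0\cdots h_m$ omits one of $h_0,\dots,h_m$. Apply (1). ∎

**Proposition 5.** Let $R$ be a finite commutative ring and $\lambda:T\to R^\times$ a homomorphism. Suppose $\varepsilon=\Pr_t(\lambda(t)-1\notin R^\times)$ is negligible. Then the line $\gamma(t)=\alpha+\beta\lambda(t)$, with $\alpha,\beta$ uniform in $R$, satisfies $(\mathrm U_s)$ for every $s$.

*Proof.* Otherwise take $F$ as above, and let $V=(R,+)$. We have $x_\omega=x_0+\beta\mu_\omega$ with $\mu_\omega=\lambda(t)(\lambda(h^\omega)-1)$. Outside probability $2^s\varepsilon$, every $\mu_\omega$ with $\omega\ne0$ is a unit. The frame with actions $\beta\mapsto\beta-v/\mu_\omega$ then shows that $U_{2^s-1}(F)$ is large.

Suppose $U_{m+2}(F)$ is large. In Lemma 3, $\psi_{\mathbf h}$ is a multiple of the character $\chi_{\mathbf h}$. A nontrivial character $\chi$ satisfies
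$$N_s(\chi)=\mathbb E\,\chi\Big(\beta\lambda(t)\prod_j(1-\lambda(h_j))\Big)\le s\varepsilon.$$
So for a large proportion of $\mathbf h$, the character $\chi_{\mathbf h}$ is trivial and $B_{\mathbf h}=R$. By Lemma 4, $U_{m+1}(F)$ is large. Iterating contradicts $U_1(F)=|\mathbb EF|^2=0$. ∎

An admissible pair satisfies $(\mathrm U_1)$, by Lemma 1. Call it *good* if it satisfies every $(\mathrm U_s)$.

**Proposition 6.** Let $(G,T)$ be admissible and satisfy $(\mathrm U_{s-1})$, where $s\ge2$. Let $L\le G$. Suppose $(\mathrm R_s)$ holds for pairs $(P,B)$ that are right-invariant under $L$ and left-invariant under a conjugate of $T$. Then $(\mathrm U_s)$ holds for right-$L$-invariant functions.

*Proof.* Otherwise take $F$ as above, which is right-$L$-invariant. For a large set of $a$, $U_s(F)$ is large for the left action of $V=aTa^{-1}$. Apply Lemma 3 with $m=s-2$.

Averaging the cube over its $V$-translates gives $N_s(\psi_{\mathbf h})\le r_s(\chi_{\mathbf h},B_{\mathbf h})$. By $(\mathrm R_s)$, a large proportion of $(x,x',\mathbf h)$ satisfy $x,x'\in B_{\mathbf h}$ and $\chi_{\mathbf h}(x)=\chi_{\mathbf h}(x')$.

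Let $\phi=F_x\overline{F_{vx'}}$ with $v$ uniform in $V$. Parseval's identity in $v$ gives
$$\mathbb E_v\big|\widehat{\Delta_h\phi}(\chi_h(x)-\chi_h(x'))\big|^2\ge\big|\widehat{\Delta_hF_x}(\chi_h(x))\big|^2\,\big|\widehat{\Delta_hF_{x'}}(\chi_h(x'))\big|^2.$$
So Lemma 4 shows that $\mathbb E_{x,x'}U_{s-1}(F_x\overline{F_{x'}})$ is large.

Write $x'=xg$ and average over $a$. Then $\mathbb E_gN_{s-1}(F\cdot\overline{F(\cdot\,g)};T)$ is large. By $(\mathrm U_{s-1})$, so is $\mathbb E_g|\mathbb E_xF(x)\overline{F(xg)}|$. This contradicts Lemma 1. ∎

## 4. Proof of Theorem B

Gluck [Gl] proved that $\varrho(g)=O(q^{-1/2})$ for noncentral $g$ in a quasisimple group of Lie type over $\mathbb F_q$. So both kinds of maximal torus $T$ in $G=\mathrm{SL}_2(q)$ are admissible. We show that they are good.

Identify $\mathbb F_q^2$ with $K=\mathbb F_q\times\mathbb F_q$ or $K=\mathbb F_{q^2}$, and let $\iota:z\mapsto\bar z$ be the conjugation of $K$. Then
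$$G=\{z+w\iota:\ z\bar z-w\bar w=1\},\qquad T=\{t\in K:\ t\bar t=1\}.$$
Put $\pi(z+w\iota)=z\bar z$. The fibres over $0$ and $1$ have density $O(1/q)$. Every other fibre has $|T|^2$ elements. It consists of at most two double cosets of $T$, of equal size, because $T\times T$ acts on $(z,w)$ through $(tt',t/t')$.

Let $a=z_1+w_1\iota$ and $b=z_2+w_2\iota$, and put $p_i=z_i\bar z_i$. Multiplying out gives
$$\pi(atb)=\alpha+\operatorname{Tr}(\beta t^2),\qquad\alpha=p_1p_2+(p_1-1)(p_2-1),\qquad\beta=z_1z_2\bar w_1w_2.$$
Since $\beta\bar\beta=p_1p_2(p_1-1)(p_2-1)$, the pair $(\alpha,\beta)$ determines $(p_1,p_2)$ up to four choices. Given $p_1,p_2\notin\{0,1\}$, the element $\beta$ is uniform on a coset of $T$.

Choose $\alpha'\in K$ uniformly with trace $\alpha$. Outside an event of probability $O(1/q)$, the law of $(\alpha',\beta)$ is then at most a constant times the uniform law on $K^2$. Moreover $\pi(atb)=\operatorname{Tr}(\alpha'+\beta t^2)$.

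Now let $(P,B)$ be $T$-bi-invariant with $r_s(P,B)$ large. By the seminorm property, we may assume that $B$ avoids the two exceptional fibres and has at most one double coset in each other fibre. Then $P=P'\circ\pi$ on $B$ for some $P'$.

The pair $(P'\circ\operatorname{Tr},\operatorname{Tr}^{-1}\pi(B))$ has large $r_s$ for the line of Proposition 5, with $R=K$ and $\lambda(t)=t^2$. So it has large col, and hence so does $(P,B)$. Thus $(\mathrm R_s)$ holds for bi-invariant pairs. By translation, it also holds when $T$ is replaced by a conjugate on the left.

Assume $(\mathrm U_{s-1})$. Proposition 6 with $L=T$ gives $(\mathrm U_s)$ for right-$T$-invariant functions. By inversion and translation, $(\mathrm U_s)$ and $(\mathrm R_s)$ hold under left-invariance by any conjugate of $T$. Proposition 6 with $L=1$ now gives $(\mathrm U_s)$ in general. So $T$ is good.

Up to total variation $O(1/q)$, a uniform element of $G$ is a uniform element of a suitably weighted random maximal torus. Lemma 2 with $g=1$ shows that $\Lambda_k(G)$ is negligible in the polynomial sense. If Theorem B failed, a sequence with $\Lambda_k(\mathrm{SL}_2(q_n))>nq_n^{-1/n}$ would contradict this. ∎

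## 5. From many lines to almost every line

From here on, negligible means tending to $0$. We pass to ultraproducts with their Loeb measures $\mu$. We use Fubini's theorem for these measures, and the fact that a measurable set is approximated from within by internal sets.

An internal map is *nonsingular* if, off an internal null set, it pushes uniform measure to at most a constant times uniform measure.

Throughout Sections 5 and 6, $(G,T)$ is admissible. So for each integer $e\ne0$, the group $A[e]$ is finite and $t\mapsto t^e$ is nonsingular.

Let $X$ be an ultraproduct of finite $T$-sets, and let $P:X\to A$ be internal. Put $\partial_hP(x)=\sum_\omega(-1)^{|\omega|}P(h^\omega x)$. Say that $P$ is *tame at $x$* if, for some $s$, $\partial_hP(x)=0$ for a positive-measure set of $h\in T^s$. This depends only on the function $t\mapsto P(tx)$, which we then also call tame.

A sequence $p(0),\dots,p(M)$ in $A$ *has degree $<s$* if its $s$th differences vanish. Then $p(n)=\sum_{j<s}\binom nja_j$. So for any $n$ and any distinct $n_1,\dots,n_s$,
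$$e\,p(n)=\sum_ie_i\,p(n_i),\tag{6}$$
with integers $e\ne0$ and $e_i$ depending only on these indices.

**Lemma 7.**

(a) Let $Y$ be an internal frame, and let $\Phi_j:X\times Y\to A$ be internal and $j$-invariant. Let $e\ne0$. For almost every $(x,w)$ with $eP(x)=\sum_j\Phi_j(x,w)$, the map $P$ is tame at $x$.

(b) Suppose $eP=\sum e_iP_i$ on a measurable set $E$, where $e\ne0$ and each $P_i$ is tame a.e. on $E$. Then $P$ is tame a.e. on $E$.

(c) Suppose $P$ is tame on $E$ and $\mu(E)>0$. There is $s$ such that, for every $M$, a positive-measure set of $(x,t)$ has the following property: the points $t^nx$, $0\le n\le M$, lie in $E$, and $n\mapsto P(t^nx)$ has degree $<s$.

*Proof.* (a) Otherwise there is an internal set $B$ of non-tame points such that the solutions with $x\in B$ have positive measure. Detect the equation with $\xi\in\widehat A$ and apply (2). This shows that $\mathbb E_\xi U_m(1_B\xi(eP))$ is large. So $e\,\partial_hP(x)=0$ on a positive-measure subset of $B\times T^m$.

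For $e=1$ this is a contradiction. In general, $\partial_hP(x)$ equals one fixed element of $A[e]$ on a positive-measure subset. The case $e=1$, with the frame $T^m$, then gives a contradiction.

(b) Split $E$ into countably many pieces, on each of which the orders $s_i$ witnessing tameness are constant. On one piece, substitute $P_i(x)=\sum_{\omega\ne0}\pm P_i(h^\omega x)$, with an independent $h\in T^{s_i}$ for each $i$. For almost every $x$ in the piece, this is valid for a positive-measure set of parameters. Apply (a) with the product frame.

(c) Choose $s$ and an internal $B\subseteq E$ such that $\partial_hP(x)=0$ on a positive-measure subset of $B\times T^s$. Parametrising each cube from its opposite vertex shows that
$$\mathcal E=\{(z,h):\ h_1\cdots h_sz\in B,\ \partial_hP(z)=0\}$$
has measure $\delta>0$.

Let $K$ be a large constant. For a positive-measure set of $(z,h,t)$, at least a proportion $\delta/2$ of the $n\in[1,K]^s$ satisfy $(z,(h_jt^{n_j})_j)\in\mathcal E$. By the multidimensional Szemerédi theorem [FK], these $n$ include a translated dilate of $\{0,\dots,M\}^s$.

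Pigeonhole on this copy and use the nonsingularity of powers. We get a positive-measure set of $(z,h,t)$ with $(z,(h_jt^{n_j})_j)\in\mathcal E$ for all $n\in\{0,\dots,M\}^s$.

Put $x=h_1\cdots h_sz$. Then $P(t^{n_1+\dots+n_s}x)$ is a sum of terms, each of which omits some $n_j$. Differencing once in each variable gives the claim. ∎

An *obstruction* is an internal pair $(P,B)$ on $G$ such that $\mu(B)>0$, $\operatorname{col}(P,B)$ is negligible, and $t\mapsto P(atb)$ is tame for almost every $(a,b)$.

**Proposition 8.** An admissible pair that is not good has an obstruction.

*Proof.* By Proposition 6 with $L=1$, some $(P,B)$ has large $r_s$ and negligible col. Put
$$S_x=\{c\in G:\ \tau\mapsto P(xc^{-1}\tau c)\text{ is tame}\},\qquad\theta(x)=\mu(S_x).$$
Then $\theta>0$ on a positive-measure part of $B$. We claim that $\theta\in\{0,1\}$ almost everywhere.

Otherwise $\{\delta\le\theta\le1-\delta\}$ has positive measure for some $\delta>0$. Apply Lemma 7(c) to $P(ab)$, with the action $(a,b)\mapsto(at,b)$. We obtain $s$ and, for every $M$, a positive-measure set of $(a,b,t)$ such that the points $x_n=at^nb$, $0\le n\le M$, satisfy $\delta\le\theta(x_n)\le1-\delta$, and $P(x_n)$ has degree $<s$.

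Write $x_n=(ata^{-1})^nx_0$. Use the coordinates $(x_0,a,t,c)$, and let $\tau$ act by $x_0\mapsto x_0c^{-1}\tau c$. The function $P(x_n)$ is tame exactly when $c\in S_{x_n}$. By (6) and Lemma 7(b), almost surely on our set, if $c$ lies in $s$ of the sets $S_{x_n}$ then it lies in all of them.

Now write $x_n=x_0(b^{-1}tb)^n$. Use the coordinates $(x_0,b,t,c)$, and let $\tau$ act by $x_0\mapsto c^{-1}\tau cx_0$. This gives the same conclusion for the sets $S_{x_n}x_n^{-1}$. Hence, almost surely on our set,
$$\sum_{n<M}\Big[\mu(S_{x_n}\triangle S_{x_{n+1}})+\mu(S_{x_n}x_n^{-1}\triangle S_{x_{n+1}}x_{n+1}^{-1})\Big]\le4s.$$

The $n$th summand is at least $\mu(S_{x_n}\triangle S_{x_n}b^{-1}tb)$. Since $(x_n,b,t)$ is uniform, Lemma 1 shows that this equals $2\theta(x_n)(1-\theta(x_n))$ almost surely. So $2M\delta(1-\delta)\le4s$, which is false for large $M$. This proves the claim.

Shrink $B$ to an internal set of positive measure on which $\theta=1$, and redefine $P$ to be $0$ outside it. By Lemma 7(b), the result is an obstruction. ∎

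Fix an obstruction $(P,B)$. We will repeatedly *expand* terms, as follows. Let $E\subseteq Z$ have positive measure, and let $(a,b):Z\to G^2$ be internal and uniformly distributed. Then for some $s$,
$$P(ab)=\sum_{\omega\ne0}(-1)^{|\omega|+1}P(ah^\omega b)\tag{7}$$
holds on a positive-measure subset of $E\times T^s$.

For $r\ge1$ let $X_r=G^{r+1}$, with
$$t\cdot(x_0,\dots,x_r)=(x_0t,\dots,x_{r-1}t,x_r),\qquad y(x)=x_0x_1\cdots x_r.$$

**Lemma 9.** The map $P\circ y$ is tame a.e. on $X_r$. If $T$ normalises an internal subgroup $J$, then $t\mapsto P(atnt^{-1}b)$ is tame for almost every $(a,n,b)\in G\times J\times G$.

*Proof.* Let $E\subseteq X_r$ have positive measure. Expand at each of the $r$ gaps in turn, with fresh parameters for every term. On a positive-measure subset of some $E\times T^N$, we get
$$P(y(x))=\sum_l\pm P(x_0\ell_{l1}x_1\cdots\ell_{lr}x_r).$$
For each $l$, the $\ell_{lj}$ are products of disjoint nonempty sets of coordinates of $T^N$. Let $\sigma_l^t$ divide one coordinate from each of these sets by $t$. This defines a frame in which the $l$th term is $l$-invariant. By Lemma 7(a), $E$ contains a positive-measure set of tame points.

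For the second statement, expand $P(anb)$ into terms $P(a\ell_{l1}n\ell_{l2}b)$. Let $\sigma_l^t$ divide a coordinate of $\ell_{l1}$ by $t$ and multiply a coordinate of $\ell_{l2}$ by $t$, and conclude in the same way. ∎

**Proposition 10.** Let $(G,T)$ be admissible, and let $R,\lambda$ be as in Proposition 5. Suppose $n:(R,+)\to G$ is a homomorphism with $t\,n(\beta)\,t^{-1}=n(\lambda(t)\beta)$, and $\mathbb E_\beta\varrho(n(\beta))$ is negligible. Then $(G,T)$ is good.

*Proof.* Otherwise take an obstruction. By Lemma 9, $t\mapsto P(a\,n(\alpha+\beta\lambda(t))\,b)$ is tame for almost all $(a,b,\alpha,\beta)$. So for some $s$, with positive probability, a cube on this curve has its base point in $B$ and its alternating $P$-sum equal to zero.

By (3), $\mathbb E_{\xi,a,b}N_s(f_\xi(a\,n(\cdot)\,b))$ is large, where $N_s$ refers to the line in $R$. By Proposition 5, $\mathbb E_{\xi,a,b}|\mathbb E_\beta f_\xi(a\,n(\beta)\,b)|^2$ is large. By (4), $\operatorname{col}(P,B)$ is large, a contradiction. ∎

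## 6. Structured extensions

Proposition 10 does not apply to anisotropic tori, such as the torus of order $q^2+q+1$ in $\mathrm{SL}_3(q)$. For these we extend an obstruction to structured sets.

Let $X$ be an ultraproduct of finite $T$-sets. A *basic function* is the standard part of $\mathbb E_{w\in Y}\prod_j\Phi_j(x,w)$, where $Y$ is an internal frame and each $\Phi_j$ is internal, 1-bounded and $j$-invariant. Basic functions are closed under products and conjugation. They include the $T$-invariant 1-bounded internal functions.

A set or function is *structured* if it is measurable, modulo null sets, for the $\sigma$-algebra generated by the basic functions. A bounded measurable $\phi$ is *Gowers-null* if $U_m(\phi)=0$ for all $m$.

A bounded function is Gowers-null exactly when it is orthogonal to all structured functions. One direction follows from (2), since basic functions span a dense subspace of the structured part of $L^2$. The other holds because $U_m(\phi)$ is the inner product of $\phi$ with a basic function.

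Structuredness is preserved by pullback along equivariant nonsingular maps, since basic functions pull back to basic functions. It is also preserved by integrating out a factor on which $T$ acts trivially, since Gowers-null functions remain so when such a factor is added.

A *sheet* is a pair $(\Omega,Q)$, with $\Omega\subseteq X$ measurable and $Q:X\to A$ internal, such that $1_\Omega(x)\xi(Q(x))$ is structured on $X\times\widehat A$. The set $\Omega$ is then structured, and restricting to a structured subset gives another sheet. Multiplying and integrating in $\xi$ shows that, for finitely many sheets and integers $e_l$,
$$\Big\{x\in\bigcap_l\Omega_l:\ \sum_le_lQ_l(x)=0\Big\}\ \text{ is structured.}\tag{8}$$

Say that a sheet on $X_r$ *descends* if $\Omega$ is covered by countably many sets $\{Q=P'\circ y\}$, with $P':G\to A$ internal.

**Proposition 11.** Let $(P,B)$ be an obstruction. There are countably many descending sheets $(\Omega,Q)$ on $X_r$ such that the sets $\Omega\cap\{Q=P\circ y\}$ cover almost all of $X_r$.

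*Proof.* Write $P_0=P\circ y$. By exhaustion, it suffices to find one descending sheet that agrees with $P_0$ on a positive-measure part of a given positive-measure set $E$.

**Step 1: constructing a sheet.** For $h\in T^s$ put
$$C(x,h)=P_0(x)-\partial_hP_0(x),\qquad\nu_x(v)=\Pr_h(C(x,h)=v).$$
By Lemma 9, we may shrink $E$ and choose $s$ and $0<\eta<1$ so that $\nu_x(P_0(x))\ge\eta$ on $E$. Call $v$ *heavy* at $x$ if $\nu_x(v)\ge\eta/2$. There are at most $2/\eta$ heavy values.

For $v\ne v'$, a random $\zeta\in\widehat A$ satisfies $|\zeta(v)-\zeta(v')|\ge1$ with probability at least $1/3$. So, after shrinking $E$, there is a finite tuple $\boldsymbol\zeta$ of characters that separates $P_0(x)$ from every other heavy value by at least $1$ in the sup norm, for all $x\in E$. Shrink $E$ again so that $\boldsymbol\zeta(P_0(x))$ stays in one ball of radius $1/4$.

Choose continuous functions $\rho$ and $\kappa$ with values in $[0,1]$ as follows. The function $\rho$ is $1$ on that ball and $0$ outside its double. The function $\kappa$ is $0$ on $[0,\eta/2]$ and $1$ on $[\eta,1]$. Put
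$$p_x(v)=\kappa(\nu_x(v))\,\rho(\boldsymbol\zeta(v)),\qquad H(x,\xi)=\sum_vp_x(v)\xi(v),$$
taking standard parts. Approximate $\kappa(\tau)/\tau$ and $\rho$ by polynomials. Then $H$ is a uniform limit of linear combinations of the functions
$$\sum_v\nu_x(v)^e(\zeta\xi)(v)=\mathbb E_{h_1,\dots,h_e\in T^s}\,\mathbb E_{\xi_2,\dots,\xi_e}\ (\zeta\xi)(C(x,h_1))\prod_{i=2}^e\xi_i\big(C(x,h_i)-C(x,h_1)\big),$$
with $e\ge1$ and $\zeta\in\widehat A$. These are basic. So $H$ is structured, and by the same formula so is $H(\cdot,1)$.

It follows that
$$\Omega=\Big\{x:\ \sum_vp_x(v)=\sum_vp_x(v)^2=1\Big\}$$
is structured, because the two sums are $H(x,1)$ and $\int|H(x,\xi)|^2d\xi$. On $\Omega$, one weight is $1$ and the others are $0$. Let $Q(x)$ be an internally chosen value of greatest weight. Then $1_\Omega\xi(Q)=1_\Omega H$, so $(\Omega,Q)$ is a sheet. Moreover $E\subseteq\Omega\cap\{Q=P_0\}$, and $Q(x)$ is heavy on $\Omega$.

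Let $O$ be a countable union of sets $\Omega\cap\{Q=P'\circ y\}$, including the one with $P'=P$, chosen to have maximal measure. It remains to show that $O$ is structured, for then $(O,Q)$ is the required sheet.

**Step 2: a second action.** For $\mathbf c\in G^{r+1}$ and $t\in T$, put $g=(c_jtc_j^{-1})_{j=0}^r$. Left multiplication by $g$ commutes with the original action on $X_r$, and it defines a second action of $T$ on the pairs $(x,\mathbf c)$. "Structured" and "Gowers-null" still refer to the original action.

We have
$$y(gx)=c_0\,t\,(c_0^{-1}x_0c_1)\,t\cdots t\,(c_r^{-1}x_r),$$
and the $r+2$ coefficients are independent and uniform. By Lemma 9, $P_0$ is tame a.e. for the second action. Hence so is $C(\cdot,h)$, for each $h$. For each $x\in\Omega$, we have $Q(x)=C(x,h)$ for a positive-measure set of $h$. By Fubini and Lemma 7(b), $Q$ is tame a.e. on $\Omega\times G^{r+1}$ for the second action.

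Let $p$ be the conditional expectation of $1_O$ on the structured sets. It vanishes off $\Omega$. Suppose $O$ is not structured. Then $\Omega'=\{\delta\le p\le1-\delta\}$ has positive measure for some $\delta>0$. By Lemma 7(c), there is $s'$ such that, for every $M$, the set
$$\mathcal G=\{(x,\mathbf c,t):\ g^nx\in\Omega'\text{ for }0\le n\le M,\text{ and }n\mapsto Q(g^nx)\text{ has degree}<s'\}$$
has positive measure. By (8), its slice at each $(\mathbf c,t)$ is structured.

**Step 3: almost surely on $\mathcal G$, if $s'$ of the points $g^nx$ lie in $O$, then all do.** Suppose not. Apply (6), and rename a point outside $O$ as $x$. We obtain integers $m_i$ and internal maps $P_i$ such that
$$x\in\Omega\setminus O,\qquad eQ(x)=\sum_ie_iP_i(y(g^{m_i}x))$$
on a set of positive measure. Put $\tilde c_j=x_0\cdots x_{j-1}c_j$. Then
$$y(g^mx)=(\tilde c_0t^m\tilde c_0^{-1})\cdots(\tilde c_rt^m\tilde c_r^{-1})\,y(x),$$
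and $(x,\tilde{\mathbf c},t)$ is uniform. Fixing a suitable $(\tilde{\mathbf c},t)$ gives $eQ=P''\circ y$ on a positive-measure subset of $\Omega\setminus O$, with $P''$ internal.

Choose an internal solution of $eP'=P''$ wherever one exists. Since $A[e]$ is finite, after adding a constant to $P'$ we have $Q=P'\circ y$ on a positive-measure subset of $\Omega\setminus O$. This contradicts the maximality of $O$.

**Step 4: a variance bound.** The function $\phi=1_O-p$ is Gowers-null. Fix $n\ne0$. By Schur's lemma, the average over $\mathbf c$ of translation by $g^n$ has norm at most $\varrho(t^n)$ on mean-zero functions on $G^{r+1}$. This is negligible for almost every $t$. Therefore
$$\int U_m\big(\phi\cdot\phi(g^n\cdot)\big)\,d\mathbf c\,dt=\int\Big(\int\Delta_h\phi\,dx\Big)^2dh\le U_{m+1}(\phi)=0.$$
So for $n\ne n'$ and almost every $(\mathbf c,t)$, the function $\phi(g^nx)\phi(g^{n'}x)$ is Gowers-null. It is thus orthogonal to the slice of $\mathcal G$. Hence
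$$\int_{\mathcal G}\Big(\frac1{M+1}\sum_{n=0}^M\phi(g^nx)\Big)^2\le\frac{\mu(\mathcal G)}{M+1}.$$
By Step 3 and the definition of $\Omega'$, the inner average has modulus at least $\delta-s'/(M+1)$ almost everywhere on $\mathcal G$. This is a contradiction for large $M$. ∎

## 7. Groups of bounded rank

Let $G=\mathbf G^\sigma$, where $\mathbf G$ is a simply connected simple algebraic group with Weyl group $W$, and $\sigma$ is a Steinberg endomorphism. We use these standard facts [C, Chapters 3 and 6]:

- Centralisers of semisimple elements of $\mathbf G$ are connected and reductive.
- In a connected reductive group, the number of $\sigma$-stable maximal tori equals the number of $\sigma$-fixed unipotent elements.

They give the following **sampling rule**. Choose uniformly a pair $(\mathbf T,x)$, where $\mathbf T$ is a $\sigma$-stable maximal torus and $x\in T=\mathbf T^\sigma$. Then choose a uniform unipotent $u\in C_G(x)$. The product $xu$ is uniform in $G$. The type of $\mathbf T$ is distributed as the $\sigma$-class of a uniform element of $W$.

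In this section the Lie type is fixed and $q\to\infty$. Almost all elements of $G$, and of each maximal torus $T$, are regular semisimple. By Gluck's bound, each $(G,T)$ is admissible. The map $(c,t)\mapsto ctc^{-1}$ is nonsingular, since a regular element has at most $|W||T|$ preimages.

Let $D=\mathbf D^\sigma$ be a maximally split torus. Take the $\sigma$-fixed points in the product of the root subgroups in the $\sigma$-orbit of the highest root $\alpha$. This orbit has size two for the Suzuki and Ree groups, and size one otherwise. The fixed points form a copy of $(\mathbb F_q,+)$, on which $d\in D$ acts by the scalar $\alpha(d)$. This scalar differs from $1$ when $d$ is regular. By Proposition 10, **$(G,D)$ is good**.

Let $\mathcal S$ be the set of regular elements of $G$ that are conjugate in $G$ into $D$.

**Lemma 12.** If $t_1,\dots,t_m\in G$ are distinct modulo the centre, then
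$$\Pr_u(ut_j\in\mathcal S\text{ for all }j)=|W^\sigma|^{-m}+o(1).$$

*Proof.* Let $\pi:\mathbf G\to\mathbf D/W$ be the conjugation quotient. By Steinberg [St], $\mathbf D/W$ is an affine space, $\pi$ is smooth at regular elements, and the irregular elements have codimension three. The map $\mathbf D\to\mathbf D/W$ is finite and flat, and it is a $W$-torsor away from the root kernels. Consider
$$\mathbf V=\{(u,d_1,\dots,d_m)\in\mathbf G\times\mathbf D^m:\ \pi(ut_j)=\pi(d_j)\text{ for all }j\}.$$
This is finite and flat over $\mathbf G$, and generically a $W^m$-torsor. So $W^m$ permutes its irreducible components transitively. Let $\Gamma$ be the stabiliser of one component. We show that $\Gamma=W^m$.

For $m=1$ the variety is irreducible, since $(c,d)\mapsto(cdc^{-1}t_1^{-1},d)$ has dense image. So in general $\Gamma$ surjects onto each factor $W$.

Let $\Sigma$ be the hypersurface of elements that are not regular semisimple. Fix a root $\alpha$ and a component $\Sigma_0$ of the hypersurface $\pi^{-1}\pi(\ker\alpha)$. This component is conjugation-invariant. Its stabiliser under right translation is therefore a proper closed normal subgroup, hence finite. So $\{g:\Sigma_0g\subseteq\Sigma\}$ is finite and conjugation-invariant, hence central.

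For any $j$ we can therefore choose $u$ such that $ut_j$ is a regular element of $\Sigma_0$ and $ut_l\notin\Sigma$ for $l\ne j$. Take a point of $\mathbf V$ above $u$ with $d_j\in\ker\alpha$. It is a smooth point, because $\pi$ is smooth at $ut_j$ and the other covers are étale there. So it lies on just one component. It is also fixed by the reflection $s_\alpha$ in the $j$th factor.

Thus $\Gamma$ contains a conjugate of that reflection. By surjectivity it contains all its conjugates in the $j$th factor. As $\alpha$ and $j$ were arbitrary, $\Gamma=W^m$, and $\mathbf V$ is irreducible.

We now use Hrushovski's form of the Lang–Weil estimate [SV]. Suppose a bijective endomorphism $\sigma$ of an irreducible variety is the $p^e$-Frobenius followed by a morphism, where the variety and the morphism have bounded complexity. Then $\sigma$ has $(1+O(p^{-e/2}))\deg\sigma$ fixed points. (Ordinary Lang–Weil suffices except for the Suzuki and Ree groups.)

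Since $\mathbf V\to\mathbf G$ is finite and equivariant, $\sigma$ has the same degree on both. So $|\mathbf V^\sigma|=(1+o(1))|G|$. For almost all $u\in G$, every $ut_j$ is regular semisimple. Such a $u$ has $|W^\sigma|^m$ fixed points above it if all $ut_j\in\mathcal S$, and none otherwise. ∎

Expanding the Gowers averages, Lemma 12 shows that
$$1_{\mathcal S}-|W^\sigma|^{-1}\ \text{ is Gowers-null for the right action of any maximal torus }T.\tag{9}$$

**Proposition 13.** For every maximal torus $T$, the pair $(G,T)$ is good.

*Proof.* Otherwise take an obstruction $(P,B)$. Apply Lemma 7(c) to $P(ab)$ on $\{ab\in B\}$, and put $x=ab$ and $u=ata^{-1}$. By nonsingularity, for some $K$ the relation
$$x\in B,\qquad P(x)=\sum_{i=1}^K(-1)^{i+1}\binom KiP(u^ix)$$
holds on a positive-measure set of $(x,u)\in G^2$. We will find a similar relation with $u\in\mathcal S$.

Expand every term by (7), inserting a factor $\gamma=ch^\omega c^{-1}$ before each letter $u$ in turn. Each expansion of a term uses a fresh parameter $(c,h)\in G\times T^s$. This is allowed because $(\text{prefix}\cdot c,\ c^{-1}\cdot\text{suffix})$ is uniform in $G^2$.

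Let $Z$ be the space of $x$, $u$ and all these parameters. On a positive-measure subset of $Z$,
$$x\in B,\qquad P(x)=\sum_l\pm P(y(\pi_lz)),\qquad\pi_lz=(\gamma_{l1}u,\dots,\gamma_{li_l}u,x)\in X_{i_l},$$
where $1\le i_l\le K$. For fixed $l$, the $\gamma_{lj}$ come from different parameters, so $\pi_l$ is nonsingular. It is equivariant when $T$ acts on $Z$ by $u\mapsto ut$.

By Proposition 11, there are descending sheets $(\Omega_l,Q_l)$ such that
$$\mathcal R=\Big\{z:\ x\in B,\ \ \pi_lz\in\Omega_l\text{ for all }l,\ \ P(x)=\sum_l\pm Q_l(\pi_lz)\Big\}$$
has positive measure. The coordinate $x$ is $T$-invariant, so $\mathcal R$ is structured by (8). By (9), $\mathcal R\cap\{u\in\mathcal S\}$ has positive measure.

Since the sheets descend, there are internal maps $P_l$ such that
$$x\in B,\qquad u\in\mathcal S,\qquad P(x)=\sum_l\pm P_l(\gamma_{l1}u\cdots\gamma_{li_l}ux)$$
on a set of positive measure.

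Each parameter $(c,h)$ was inserted at a single position $j$. Replace its $c$ by $\tilde c=u^{j-1}c$, which preserves the measure. The $l$th word becomes $\tilde\gamma_{l1}\cdots\tilde\gamma_{li_l}u^{i_l}x$, where the $\tilde\gamma$ depend only on the new parameters. Fix those parameters suitably, and collect the terms with equal $i_l$. We obtain internal maps $\Psi_i:G\to A$ with
$$P(x)=\sum_{i=1}^K\Psi_i(u^ix)$$
on a positive-measure subset of $B\times\mathcal S$.

Write $u^ix=x(x^{-1}ux)^i$, and detect the equation with $\xi\in\widehat A$. Apply Lemma 2 with $g=1$ and a random conjugate of $D$. It shows that $\mathbb E_\xi N_{K+1}(1_B\xi(P);D)$ is large. Since $(G,D)$ is good, $\operatorname{col}(P,B)$ is large. This is a contradiction. ∎

The sampling rule and Lemma 2, with $g=1$, now give $\Lambda_k(G)\to0$ in bounded rank.

## 8. Large rank and alternating groups

### Classical groups of growing rank

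Keep $\mathbf G$ simply connected, and let $q$ be arbitrary. Write the roots in standard coordinates $e_1,\dots,e_n$, with $n\to\infty$. Sample $(\mathbf T,x,u)$ as in Section 7.

On the characters of $\mathbf T$, $\sigma$ acts as $q\tau$ for a signed permutation $\tau$. Up to conjugacy, $\tau$ is uniform in $S_n$, in $-S_n$, in $W(B_n)$, or in a coset of $W(D_n)$.

Call a cycle of $\tau$ *eligible* if it has length $2m$, where $m$ is even and $\sqrt n\le m\le n/10$, and $\tau^{2m}$ is the identity on it. The number of eligible cycles has mean $\asymp\log n$. Its second factorial moment is the square of its mean. So one exists with probability $1-o(1)$.

Choose one at random, take a basis vector $e$ in it, and put
$$\alpha_j=\tau^j(e-\tau^me),\qquad0\le j<m.$$
These roots have disjoint supports and form a Levi subsystem of type $A_1^m$. They generate a $\sigma$-stable subgroup $\mathrm{SL}_2^m$, with fixed group $H\cong\mathrm{SL}_2(q^m)$. Since $\tau^m\alpha_0=-\alpha_0$, the torus $T_1=H\cap T$ is cyclic of order $q^m+1$.

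Let $\beta$ be a root that is not orthogonal to all the $\alpha_j$. With a suitable parametrisation, it restricts to $T_1$ as $\zeta\mapsto\zeta^{\sum_{j<m}n_jq^j}$, where $1\le\sum|n_j|\le2$. Using $\zeta^{q^m}=\zeta^{-1}$, its kernel has order at most $q^{m/2}+1$.

Let $z$ be uniform in $T_1$. Outside probability $O(n^2q^{-m/2})=o(1)$, no such root equals $1$ at $x$ or at $xz$. In that case $C_{\mathbf G}(x)=C_{\mathbf G}(xz)$, and this group centralises $T_1$. So with probability $1-o(1)$, $T_1$ centralises $g=xu$. By the sampling rule, $gz$ is within $o(1)$ of uniform.

Larsen, Shalev and Tiep [LST, Theorem 4.3.6] proved that $\varrho(h)\le q^{-\sqrt m/481}$ if every eigenspace of $h$ on the natural module has codimension at least $m$. This applies to every noncentral $h\in H$, since $h$ is nonscalar on $m$ independent invariant planes. So $\mathbb E_H\varrho\to0$.

By Section 4, $(H,T_1)$ is good. Apply this to the functions $h\mapsto f(ahb)$ and use (4). We get $N_k(f;T_1)\to0$ for all 1-bounded $f$ on $G$ of mean zero. Lemma 2, with the trivial subgroup on the exceptional event, gives $\Lambda_k(G)\to0$.

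### Alternating groups

Müller and Schlage-Puchta [MS] proved the following for large $n$. If $g\in S_n$ has at most $f$ fixed points, where $1\le f\le n$, then every irreducible character satisfies
$$|\chi(g)|\le\chi(1)^{1-\log(n/f)/(32\log n)}.$$
Nonlinear characters have degree at least $n-1$. Hence $\varrho(g)\to0$ in $A_n$ whenever $g$ has $o(n)$ fixed points and a repeated cycle length. The last condition ensures that the two constituents of a split character agree at $g$.

Let $L,L'\to\infty$ sufficiently slowly, with $\prod(1-1/\ell)\le L^{-2}$, the product being over primes $\ell\in[L^2,L']$. Let $g$ be uniform in $A_n$, and call a cycle *long* if its length is at least $n/L$.

The expected number of $m$-cycles is at most $2/m$. So the other cycles cover at most $2n/L$ points on average. Also, the expected number of long cycles whose length has no prime factor in $[L^2,L']$ is $O(1/L)$.

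Thus, with probability $1-o(1)$, the long cycles $c_1,\dots,c_r$ cover $n-o(n)$ points, and each length $m_j$ has a prime factor in $[L^2,L']$. Let $\ell_j$ be the least one. Note that $r\le L$.

Let $T_j\le\langle c_j\rangle$ have order $\ell_j$, and put $T=\prod T_j$. On the exceptional event, put $T=1$. For all but at most one residue $a$ modulo $\ell_j$, the power $c_j^{1+am_j/\ell_j}$ is again an $m_j$-cycle. So for uniform $z\in T$, $gz$ has the cycle type of $g$ with probability at least $1-1/L$. Its law is $S_n$-conjugation-invariant, so it is within $1/L$ of uniform.

Off the exceptional event, $(A_n,T)$ is admissible. Indeed, $T[e]$ is eventually trivial for each $e$, and almost every $z\in T$ has all coordinates nontrivial.

Embed $T_j$ in the multiplicative group of the field $K_j$ of order $3^{\ell_j-1}$. The group $T_j$ acts freely on the support of $c_j$. Group its orbits $|K_j|$ at a time, and identify each group with the regular action of $K_j\rtimes T_j$. Let $K_j$ fix all remaining points. Fewer than $\ell_j|K_j|$ of these lie in the support of $c_j$.

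This embeds the additive group of $R=\prod K_j$ in $A_n$, since it has odd order. The group $T$ acts on it by scalars $\lambda(t)$, and $\lambda(t)-1$ is a unit with probability at least $1-1/L$. Almost every element of $R$ has $o(n)$ fixed points and repeated cycle lengths. By Proposition 10, $(A_n,T)$ is good. Lemma 2 gives $\Lambda_k(A_n)\to0$.

### Proof of Theorem A

The quantity $\Lambda_k$ does not increase on passing to a quotient. So a simple group of Lie type may be replaced by its simply connected form. By the classification of finite simple groups, a sequence of counterexamples would have a subsequence consisting of groups of one Lie type with $q\to\infty$, of classical groups of growing rank, or of alternating groups. Sections 7 and 8 exclude all three cases. ∎
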